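\documentclass[reqno,twoside]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\HH}{\mathcal H}
\newcommand{\LL}{\mathcal L}
\newcommand{\E}{\mathcal E}
\newcommand{\T}{\mathcal T}
\newcommand{\Os}{\mathcal O}
\newcommand{\K}{\mathcal K}
\newcommand{\M}{\mathcal M}
\newcommand{\loc}{{\rm loc}}
\newcommand{\step}[1]{\medskip\noindent{\sf #1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\Dev}{Dev}

\title[Continuity of the stress in scalar Hencky plasticity]{H\"older continuity of the stress in scalar Hencky plasticity up to dimension seven}
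\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the minimizers of the functional of scalar Hencky plasticity, whose integrand is quadratic in the unit ball and grows like the norm outside of it. We prove that the stress is locally H\"older continuous in every dimension $n\le7$. No assumption is made on the plastic zone or on the boundary data, there are no exceptional points, and the estimate depends on $n$ only. The dimension is sharp: for $n\ge8$ the stress can be discontinuous, although it is still H\"older continuous outside a closed $\HH^{n-2}$-negligible set. The proof combines a monotonicity formula for the plastic strain, the regularity theory of almost minimal boundaries, and a rigidity theorem in a half-space.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about the interior regularity of the stress in scalar perfect plasticity, in arbitrary space dimension. Given an open set $\Omega\subset\R^n$, we consider for $u\in BV(\Omega)$ the functional
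\begin{equation}\label{eq:I}
\mathcal I(u;\Omega):=\int_\Omega W(\nabla u)\,dx+|D^su|(\Omega),\qquad
W(\xi):=\begin{cases}\frac12|\xi|^2&\text{if }|\xi|\le1,\\ |\xi|-\frac12&\text{if }|\xi|>1,\end{cases}
\end{equation}
where $Du=\nabla u\,\LL^n+D^su$ is the Lebesgue decomposition of $Du$. The \emph{stress} and the \emph{plastic strain} of a minimizer are
$$\sigma:=DW(\nabla u)=\frac{\nabla u}{\max\{1,|\nabla u|\}},\qquad p:=Du-\sigma\LL^n.$$
Formally, they solve
$$\Div\sigma=0,\qquad|\sigma|\le1,\qquad Du=\sigma+p,\qquad p=\sigma|p|.$$
So $u$ is harmonic in the elastic zone $\{|\sigma|<1\}$, its level sets are minimal hypersurfaces in the plastic zone $\{|\sigma|=1\}$, and the two zones meet along a free boundary.

The displacement $u$ has no regularity to speak of: every $f(x_n)$ with $Df\ge\LL^1$ is a minimizer. The stress is better behaved. It is determined by the boundary data, and it belongs to $H^1_\loc$ (see \cite{FS,BeF}, and \cite{BGM} for recent extensions). It is also smooth on an open set, outside of which $|\sigma|=1$ almost everywhere \cite{HK,AG,FS}. These results leave open whether $\sigma$ is continuous in the plastic zone and across the free boundary.

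In the plane, Seregin \cite{Se} gave criteria for the continuity of the stress. Babadjian and Francfort \cite{BF1,BF2} analyzed the straight characteristics of the plastic zone, and deduced that, if $\{|\sigma|=1\}$ is convex, then $\sigma$ is continuous outside at most two points \cite[Theorem 4.1]{BF2}. They point out that their method is restricted to $n=2$. The same is true of the use of a stream function, which leads to a problem with a gradient constraint, akin to those of \cite{DS}. The higher dimensional theory of very degenerate equations \cite{SV,CF} requires ellipticity for \emph{large} gradients, which is the opposite of our situation. For general degenerate convex integrands, the gradient of a minimizer can be discontinuous in $\R^4$ \cite{Mo}. We know of no continuity result for $\sigma$ in the plastic zone when $n\ge3$.

\medskip

Our main result, Theorem \ref{thm:main}, is that for $n\le7$ the stress of \emph{every} local minimizer in a ball $B_r$ satisfies
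$$|\sigma(x)-\sigma(y)|\le C\left(\frac{|x-y|}{r}\right)^\alpha\quad\text{for all }x,y\in B_{r/2},$$
where $\alpha$ and $C$ depend on $n$ only. Example \ref{ex:8} shows that continuity fails for $n\ge8$.

\begin{remark}
The case $n=2$ describes anti-plane shear for a Von Mises material. There, the theorem removes both the convexity hypothesis and the two exceptional points of \cite[Theorem 4.1]{BF2}. Its main content, however, lies in the range $3\le n\le7$. We do not address the uniqueness of $u$, the optimal value of $\alpha$, or the vectorial model.\hfill\P
\end{remark}

The proof starts from the observation that the function $q:=\frac12(1-|\sigma|^2)$ and the plastic strain are tied by the identity
$$\Div\Div\big(|p|(I-\sigma\otimes\sigma)\big)=\Delta q+{\rm tr}\big((\nabla\sigma)^2\big)\ge0.$$
The sign implies that $r^{1-n}|p|(B_r)$ increases with $r$, as it does for the mass of a stationary varifold.

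We first treat stresses which are close to a constant. At each scale, either the plastic zone is thick and $q$ decays, or it is thin and $|p|$ decays. This handles the modulus of $\sigma$, up to an error which is quadratic in its oscillation. To control that error we show that the level sets of $u$, once corrected on a small set, are much closer to minimizing area than the size of $q$ would suggest. De Giorgi's excess decay then makes each of them very flat, and they are almost parallel because they do not cross.

We must then reach a scale at which $\sigma$ is close to a constant. If none exists, the monotonicity formula produces an area-minimizing hypersurface calibrated by a blow-up of $\sigma$. For $n\le7$ this is a hyperplane. The use of Bernstein's theorem at this point goes back, for elliptic integrands, to Simon \cite{Si}. It remains to show that the stress is constant on both sides of the hyperplane. For general divergence free fields such a statement is false when $n\ge4$, as shown by Leonardi and Saracco \cite{LS}. We prove it by constructing envelopes of the level sets of $u$ which are sub- and supersolutions of the minimal surface equation, in spite of the elastic zone.

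\medskip

Section \ref{sec:not} collects the classical results that we use. Section \ref{sec:stat} states the theorems, gives the example, and reduces the problem to Lipschitz solutions, whose structure is described in Section \ref{sec:struct}. Section \ref{sec:eps} deals with almost constant stresses, and Section \ref{sec:lim} with rigidity in a half-space. The proofs are completed in Section \ref{sec:proof}.

\section{Notation and preliminaries}\label{sec:not}

We write $x=(x',x_n)$. Balls of $\R^n$ and $\R^{n-1}$ are denoted by $B_r(x)$ and $B'_r(x')$, and the center is omitted when it is $0$. The letter $e$ always stands for a unit vector. Unless otherwise stated, $c$ and $C$ are positive constants depending on $n$ only. For a vector field $X$ we set $(\nabla X)_{ij}=\partial_jX_i$ and $\curl X=\nabla X-\nabla X^T$. Throughout, $T(s):=\min\{s_+,1\}$.

If $Z$ is a bounded vector field and $v\in BV_\loc$, and if either $\Div Z=0$, or $\Div Z\in L^1_\loc$ and $v$ is bounded, then
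$$[Z\cdot Dv]:=\Div(vZ)-v\Div Z$$
is a measure with $|[Z\cdot Dv]|\le\|Z\|_\infty|Dv|$. Its absolutely continuous part is $Z\cdot\nabla v$, and it obeys the Gauss--Green and coarea formulas \cite{A}.

For a set $F$ of locally finite perimeter, put $P(F;B)=|D\chi_F|(B)$ and
\begin{align*}
\Exc(F,r,e)&:=r^{1-n}\big(P(F;B_r)-e\cdot D\chi_F(B_r)\big),\qquad\Exc(F,r):=\min_e\Exc(F,r,e),\\
\Dev(F,r)&:=r^{1-n}\sup\{P(F;B_r)-P(F';B_r):\ F'\triangle F\subset\subset B_r\}.
\end{align*}

\begin{theorem}\label{thm:gmt}
The following holds.
\begin{itemize}
\item[(i)] If $n\le7$, a set which locally minimizes perimeter in $\R^n$ is $\emptyset$, $\R^n$ or a half-space.
\item[(ii)] If $F$ minimizes perimeter in $B_1$ and $|(F\triangle H)\cap B_1|\le\eta\le c$ for a half-space $H$, then, up to a null set, $(F\triangle H)\cap B_{1/2}$ lies within distance $C\eta$ of $\partial H$.
\item[(iii)] There is $\vartheta_0=\vartheta_0(n)\in(0,1)$ such that every set $F$ with $\Exc(F,r)\le c$ satisfies
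$$\Exc(F,\vartheta_0r)\le\vartheta_0\Exc(F,r)+C\Dev(F,r).$$
\end{itemize}
\end{theorem}

Item (i) is \cite[Theorem 17.3]{G}. In (ii), the density estimates and De Giorgi's theorem \cite{G} show that $\partial F$ is, in $B_{3/4}$, a minimal graph over $\partial H$ with small gradient, so that its height is bounded by its $L^1$ norm. Item (iii) is De Giorgi's lemma in the form given by Tamanini \cite[Section 2, Main Lemma]{Ta}. There the factor is $C\vartheta_0^2$, with $\vartheta_0$ arbitrary.

\begin{lemma}\label{lem:flat}
Assume that $\Exc(F,r,e)\le\eta^2\le c$.
\begin{itemize}
\item[(i)] There is $s$ such that $|(F\triangle\{x\cdot e>s\})\cap B_{r/2}|\le C\eta r^n$.
\item[(ii)] If $F'\triangle F\subset\subset B_r$ and $P(F';B_r)\le P(F;B_r)$, then $|F\triangle F'|\le C\eta r^n$.
\end{itemize}
\end{lemma}

\begin{proof}
Take $r=1$ and $e=e_n$. Since $|D\chi_F(B_1)|\le C$, we have $P(F;B_1)\le C$. By the Cauchy--Schwarz inequality, $|D_i\chi_F|(B_1)\le C\eta$ for $i<n$. Let $f(\tau)$ be the fraction of $B'_{1/2}\times\{\tau\}$ occupied by $F$, for $|\tau|<1/2$. Poincar\'e's inequality on slices shows that $\chi_F-f(x_n)$, and hence $f(1-f)$, has $L^1$ norm at most $C\eta$. The negative variation of $f$ is at most $C\eta^2<1/2$, so $\{f\ge3/4\}$ lies above $\{f\le1/4\}$. This gives (i). In (ii), $D\chi_{F'}(B_1)=D\chi_F(B_1)$, so $\Exc(F',1,e)\le\eta^2$ and $|F\triangle F'|\le C|D_1(\chi_F-\chi_{F'})|(B_1)\le C\eta$.
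\end{proof}

Finally, let $\M h:=\Div(\nabla h/\sqrt{1+|\nabla h|^2})$ on $\R^{n-1}$. A $1$-Lipschitz viscosity solution of $\M h\le0$ is a supersolution of a uniformly elliptic Pucci equation. The weak Harnack inequality \cite[Theorem 4.8]{CC}, applied to $h-\inf h$ on large balls, therefore gives the following.

\begin{lemma}\label{lem:harnack}
Let $h$ be $1$-Lipschitz and bounded below on $\R^{n-1}$, with $\M h\le0$ in the viscosity sense. Then $|\{h>\inf h+\e\}\cap B'_R|=o(R^{n-1})$ as $R\to\infty$, for every $\e>0$. If the infimum is attained, $h$ is constant.
\end{lemma}

\section{Statement of the problem}\label{sec:stat}

\subsection{The main results}

We call $u\in BV_\loc(\Omega)$ a \emph{local minimizer} if $\mathcal I(u;\Omega')\le\mathcal I(v;\Omega')$ whenever $\Omega'\subset\subset\Omega$ and $v-u$ has compact support in $\Omega'$. This covers the solutions of the Dirichlet and mixed problems of \cite{BF1,BF2}.

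\begin{theorem}\label{thm:main}
Let $n\le7$. There exist $\alpha\in(0,1)$ and $C>0$, depending on $n$ only, such that the stress of any local minimizer in $\Omega\subset\R^n$ belongs to $C^{0,\alpha}_\loc(\Omega;\R^n)$, and
$$[\sigma]_{C^{0,\alpha}(B_{r/2}(x))}\le Cr^{-\alpha}\quad\text{whenever }B_r(x)\subset\Omega.$$
\end{theorem}

\begin{theorem}\label{thm:partial}
In every dimension $n\ge2$ there is $\alpha>0$ such that the stress of any local minimizer is locally $C^{0,\alpha}$ outside a relatively closed $\HH^{n-2}$-negligible subset of $\Omega$.
\end{theorem}

\begin{corollary}\label{cor}
Let $n\le7$ and let $u$ be a local minimizer in $\Omega$.
\begin{itemize}
\item[(i)] The flow rule holds in the form $Du=\sigma(\LL^n+|p|)$, with $|p|$ carried by the closed set $\{|\sigma|=1\}$. In the open set $\{\sigma\ne0\}$, the essential boundary of every superlevel set of $u$ is a $C^{1,\alpha}$ hypersurface with normal $\sigma/|\sigma|$.
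\item[(ii)] If $\Omega=\R^n$, then $\sigma$ is constant. Thus either $u$ is affine, or $u=f(x\cdot e)$ with $Df\ge\LL^1$.
\end{itemize}
\end{corollary}

\begin{example}[\bf A discontinuous stress in $\R^8$]\label{ex:8}
By \cite{BDG,HS}, each side of the Simons cone in $\R^4\times\R^4$ is foliated by the dilates $tS^\pm$, $t>0$, of a smooth area-minimizing hypersurface $S^\pm$. This hypersurface is transverse to the rays and invariant under $O(4)\times O(4)$. It has exactly one three-dimensional orbit, which we place on the unit sphere.

Set $u=\pm t$ on $tS^\pm$ and $u=0$ on the cone. The superlevel sets of $u$ minimize perimeter, so $u$ is of least gradient. By homogeneity, $|\nabla u|=1/|x\cdot\nu|$ on $S^\pm$, where $\nu$ is the unit normal. Now $|x\cdot\nu|$ is a positive Jacobi field, hence superharmonic on $S^\pm$. It depends only on the distance to the three-dimensional orbit, so it is a nonincreasing function of that distance, and $|x\cdot\nu|\le1$. Therefore $|\nabla u|\ge1$ almost everywhere.

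Since $W(\xi)\ge|\xi|-\frac12$, with equality for $|\xi|\ge1$, the function $u$ is a local minimizer in $\R^8$. Its stress $\nabla u/|\nabla u|$ is $0$-homogeneous and not constant, so it is discontinuous at $0$. Adding variables gives an example for every $n\ge8$.\hfill\P
\end{example}

\subsection{Reduction to Lipschitz solutions}

From now on, a \emph{solution} is a locally Lipschitz function $u$ with $\Div DW(\nabla u)=0$. Solutions are preserved by rigid motions, by $u\mapsto-u$, by the addition of constants, and by the dilations $u\mapsto u(r\,\cdot)/r$. None of our estimates will depend on the Lipschitz constant. This suffices, because of the next lemma.

\begin{lemma}\label{lem:approx}
Let $u$ be a local minimizer and let $B\subset\subset\Omega$ be a ball with $|Du|(\partial B)=0$. There are solutions $u_k$ in $B$, with $\nabla u_k$ bounded in $L^1(B)$, whose stresses converge to $\sigma$ in $L^2(B)$.
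\end{lemma}

\begin{proof}
Take smooth functions $\varphi_k$ with $\delta_k:=\|\varphi_k-u\|_{L^1(\partial B)}\to0$. They satisfy the bounded slope condition. The Hilbert--Haar theorem \cite[Chapter 1]{G2}, applied to $W+\delta|\cdot|^2$ with $\delta\to0$, gives a Lipschitz solution $u_k$ equal to $\varphi_k$ on $\partial B$. By minimality, $\mathcal I(u;B)\le\mathcal I(u_k;B)+\delta_k$. Since $W$ is convex and $DW$ is $1$-Lipschitz,
$$W(\nabla u)\ge W(\nabla u_k)+\sigma_k\cdot(\nabla u-\nabla u_k)+\tfrac12|\sigma-\sigma_k|^2.$$
We integrate, add $|D^su|\ge[\sigma_k\cdot Du]^s$, and use the Gauss--Green formula to get
$$\mathcal I(u;B)\ge\mathcal I(u_k;B)-\delta_k+\tfrac12\|\sigma-\sigma_k\|_{L^2(B)}^2.$$
Thus $\mathcal I(u_k;B)$ is bounded and $\|\sigma-\sigma_k\|_{L^2(B)}^2\le4\delta_k$.
\end{proof}

A solution remains one if a variable is added, so we assume from here on that $n\ge3$.

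\section{The structure of solutions}\label{sec:struct}

Let $u$ be a solution, and set
$$\mu:=\max\{1,|\nabla u|\},\qquad q:=\tfrac12(1-|\sigma|^2),\qquad\Pi:=|\sigma|^2I-\sigma\otimes\sigma.$$
Then $\nabla u=\mu\sigma$, $|p|=\mu-1$ and $q|p|=0$. Also $\sigma\cdot\nabla u\ge|\nabla u|-\frac14$, and $\sigma\cdot\nabla u=|\nabla u|$ on $\{q=0\}$. For a nondecreasing Lipschitz function $g$, the divergence theorem gives
\begin{equation}\label{eq:flux}
\int_{B_r(x)}\sigma\cdot\nabla g(u)\,dx\le Cr^{n-1}\operatorname*{osc}_{B_r(x)}g(u).
\end{equation}
If moreover $g'\le1$, then
\begin{equation}\label{eq:coerc}
(\sigma-e_n)\cdot\nabla(g(u)-x_n)=g'(u)\mu(|\sigma|^2-\sigma_n)+1-\sigma_n\ge\tfrac12|\sigma-e_n|^2.
\end{equation}
This is clear if $|\sigma|=1$. If $\mu=1$, it suffices to check it for $g'=0$ and $g'=1$.

\subsection{Differential identities}

\begin{lemma}\label{lem:H1}
We have $\sigma\in H^1_\loc$ and $\int\zeta^2|\nabla\sigma|^2\le4\int|\nabla u||\nabla\zeta|^2$ for all $\zeta\in C_c^\infty$.
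\end{lemma}

\begin{proof}
If $\tilde u$ is a translate of $u$, then $(\tilde\sigma-\sigma)\cdot\nabla(\tilde u-u)\ge\frac12(\mu+\tilde\mu)|\tilde\sigma-\sigma|^2$. Test the difference of the two equations with $\zeta^2(\tilde u-u)$ and pass to the limit in the difference quotients.
\end{proof}

We may thus define
$$Y:=(\curl\sigma)\sigma=(\nabla\sigma)\sigma+\nabla q,\qquad A:={\rm tr}\big((\nabla\sigma)^2\big).$$
Note that $Y\cdot\sigma=0$. Since $\Div\sigma=0$, we have for every constant $\xi\in\R^n$
\begin{equation}\label{eq:null}
A=\Div\big((\nabla\sigma)\sigma\big)=\Div\Div\big((\sigma-\xi)\otimes(\sigma-\xi)\big).
\end{equation}

\begin{lemma}\label{lem:sign}
Almost everywhere, $qY=0$, $\curl\sigma=Y\otimes\sigma-\sigma\otimes Y$ and $A\ge0$. Moreover,
$$\Lambda:=\Div Y=\Delta q+A$$
is a nonnegative measure.
\end{lemma}

\begin{proof}
Take the curl of $q\nabla u=q\sigma$. Since $\nabla q=0$ a.e.\ on $\{q=0\}$, we get $q\curl\sigma=0$. So, on $\{q>0\}$, $Y=0$ and $A=|\nabla\sigma|^2$.

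Viewing $\sigma$ as a $1$-form, $\sigma\wedge du=0$ implies $d\sigma\wedge du=0$. On $\{q=0\}$ this reads $d\sigma\wedge\sigma=0$, which is the formula for $\curl\sigma$. On that set we also have $(\nabla\sigma)^T\sigma=0$ and $(\nabla\sigma)\sigma=Y$. Hence $S:=\nabla\sigma-Y\otimes\sigma$ is symmetric, $S\sigma=0$, and $A=|S|^2$.

Let $0\le\zeta\in C_c^\infty$ and test $\Div(Y-\nabla q)=A$ with $\zeta T(q/\delta)$. The field $Y$ does not contribute, and we obtain $\int T(q/\delta)\nabla q\cdot\nabla\zeta\le\int A\zeta$. Letting $\delta\to0$ yields $\Delta q+A\ge0$.
\end{proof}

\begin{lemma}\label{lem:renorm}
Let $\varrho:=1-1/\mu$ and $\mathsf w:=g(u)\mu\varrho^2$, where $g\ge0$ is Lipschitz. Then
\begin{gather}
\Div\Div(|p|\Pi)=\Lambda,\label{eq:id1}\\
\Div\Div(\mathsf w\Pi)\ge2g(u)\frac{|Y|^2}{\mu},\qquad\curl(\mathsf w\sigma)=-2g(u)\varrho\curl\sigma.\label{eq:id2}
\end{gather}
\end{lemma}

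\begin{proof}
Let $\mu_\delta$ be a mollification of $\mu$. We have $\curl(\mu\sigma)=0$, $\mu\in L^\infty_\loc$ and $\sigma\in H^1_\loc$. The commutator lemma \cite[Lemma II.1]{DL} then gives $\curl(\mu_\delta\sigma)\to0$ in $L^2_\loc$, that is,
$$\sigma\otimes\nabla\mu_\delta-\nabla\mu_\delta\otimes\sigma\to-\mu\curl\sigma,\qquad\text{whence}\qquad\Pi\nabla\mu_\delta\to\mu Y.$$
Let $b\in C^1([1,\infty))$ with $b(1)=0$, so that $b(\mu)\nabla q=0$. We expand $\curl(b(\mu_\delta)\sigma)$ and $\Div(b(\mu_\delta)\Pi)$, using $\Div\Pi=-Y-\nabla q$, and let $\delta\to0$. This gives
$$\curl(b(\mu)\sigma)=(b-\mu b')\curl\sigma,\qquad\Div(b(\mu)\Pi)=(\mu b'-b)Y.$$
For $b=\mu-1$ we have $\mu b'-b=1$, which proves \eqref{eq:id1}. For $b=\mu\varrho^2$ we have $\mu b'-b=2\varrho$. Furthermore, since $\Lambda\ge0$ and $\Pi Y=Y$,
$$\Div\big((1-1/\mu_\delta)Y\big)\ge\mu_\delta^{-2}\,Y\cdot\Pi\nabla\mu_\delta\to|Y|^2/\mu\quad\text{in }L^1_\loc.$$
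This proves \eqref{eq:id2} for $g=1$. The factor $g(u)$ can be inserted because $\nabla u$ is parallel to $\sigma$, $\Pi\nabla u=0$ and $Y\cdot\nabla u=0$.
\end{proof}

\subsection{Monotonicity and density}

\begin{proposition}\label{prop:mono}
For balls contained in the domain, $r^{1-n}\int_{B_r(y)}|p|$ and $\Theta(r):=r^{1-n}\int_{B_r(y)}\mathsf w$ are nondecreasing in $r$, and
\begin{equation}\label{eq:mono}
\Theta(4r)-\Theta(2r)\ge c\,r^{3-n}\int_{B_r(y)}g(u)\frac{|Y|^2}{\mu}\,dx.
\end{equation}
\end{proposition}

\begin{proof}
Take $y=0$. Let $\psi\ge0$ be smooth, nonincreasing, equal to $1$ on $[0,3/4]$ and to $0$ on $[1,\infty)$. Put $\zeta(x)=\int_{|x|}^\infty s\psi(s/r)\,ds$. On $\{q=0\}$, where $\mathsf w$ is supported, $\Pi$ is a projection of rank $n-1$, so
$$\Pi:D^2\zeta\le-(n-1)\psi(|x|/r)-\tfrac{|x|}r\psi'(|x|/r).$$
Testing \eqref{eq:id2} with $\zeta$, we find
$$\frac d{dr}\Big(r^{1-n}\int\mathsf w\,\psi(|x|/r)\,dx\Big)\ge2r^{-n}\int\zeta g(u)\frac{|Y|^2}\mu\,dx.$$
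Since $\zeta\ge cr^2$ on $B_{r/2}$, we conclude by integrating and letting $\psi\to\chi_{[0,1)}$. The same computation applies to \eqref{eq:id1}.
\end{proof}

\begin{lemma}\label{lem:dens}
If $u$ is a solution in $B_r(x)$, each of the sets $\{u>u(x)-r\}$ and $\{u<u(x)+r\}$ occupies a measure at least $cr^n$ of $B_r(x)$.
\end{lemma}

\begin{proof}
The field $(\sigma,-q)$ is divergence free in $\R^{n+1}$, has norm at most $1$, and satisfies $(\sigma,-q)\cdot(\nabla u,-1)\ge\frac12\sqrt{1+|\nabla u|^2}$. Let $V(s)$ be the volume of the subgraph of $u$ in the ball of center $(x,u(x))$ and radius $s$. By the divergence theorem, the area of the graph in that ball is at most $2V'(s)$. The isoperimetric inequality gives $V^{n/(n+1)}\le CV'$, so $V(r)\ge cr^{n+1}$. Project onto $\R^n$, and repeat the argument with $-u$.
\end{proof}

\section{Continuity of the stress near a constant state}\label{sec:eps}

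This section holds in every dimension. We set $\theta:=1/32$ and
\begin{gather*}
Q(r):=\fint_{B_r}q,\qquad m(r):=\fint_{B_r}|p|,\qquad\ell(r):=r^{2-n}\Lambda(B_r),\\
\E(r):=\min_e\fint_{B_r}(1-\sigma\cdot e),\quad\T(r):=\min_e\fint_{B_r}|\sigma-e|^2,\quad\Os(r):=\min_{\xi\in\R^n}\fint_{B_r}|\sigma-\xi|^2.
\end{gather*}
These quantities are invariant under dilations, and $\E=Q+\frac12\T$. Testing \eqref{eq:null} and \eqref{eq:id1} with a cut-off function gives, for a solution in $B_r$,
\begin{equation}\label{eq:basic}
r^{2-n}\int_{B_{3r/4}}A\le C\T(r),\qquad\ell(r/2)\le Cm(r).
\end{equation}
In the same way, $\Delta q=\Lambda-A$ has mass at most $C\E(1)$ in $B_{2/3}$ when $r=1$. Elliptic estimates with measure data yield
\begin{equation}\label{eq:W1p}
\|q\|_{W^{1,1+1/n}(B_{1/2})}\le C\E(1).
\end{equation}
Finally, Green's formula for averages over concentric balls gives
\begin{align}
Q(\theta r)&\le Q(r)-c\,\ell(r/2)+Cr^{2-n}\int_{B_r}A,\label{eq:M1}\\
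Q(r')&\ge Q(r)-C\ell(r)\qquad\text{for }\theta r\le r'\le r.\label{eq:M2}
\end{align}

\subsection{The thickness of the plastic zone}

\begin{lemma}\label{lem:thin}
Let $u$ be a solution in $B_r$. If $Q(r/8)>0$ and $\ell(r/2)\le\kappa Q(r/8)$ with $\kappa\le c$, then
$$m(\theta r)\le C\kappa\min\{m(r),1\}.$$
\end{lemma}

\begin{proof}
Take $r=1$. If $y\in B_{1/8}$ is a Lebesgue point of $q$ with $q(y)=0$, then $\Delta q\le\Lambda$ implies
$$2^{-n}Q(1/8)\le\fint_{B_{1/4}(y)}q\le C\int_0^{1/4}\frac{\Lambda(B_s(y))}{s^{n-1}}\,ds.$$
So $\Lambda(B_s(y))\ge cQ(1/8)s^{n-1}$ for some $s\le1/4$. By Vitali's lemma, $\{q=0\}\cap B_{1/8}$ is covered, up to a null set, by balls $B_{s_i}(y_i)$ with $\sum s_i^{n-1}\le C\kappa$. For small $\kappa$, all $s_i$ are less than $1/100$. Applying Proposition \ref{prop:mono} to those balls which meet $B_\theta$, we get
$$\int_{B_\theta}|p|\le C\sum_is_i^{n-1}\int_{B_{1/16}}|p|\le C\kappa\int_{B_{1/16}}|p|.$$

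It remains to bound the last integral by $C$. Let $t$ be a median of $u$ in $B_{1/8}$ and $v:=T((u-t)/K)$. We use $|\nabla u|\le1$ on $\{q>0\}$, and \eqref{eq:flux} on each covering ball, to find $\int_{B_{1/8}}|\nabla v|\le C(1/K+\kappa)$. By Poincar\'e's inequality, $|\{u\ge t+K\}\cap B_{1/8}|\le C(1/K+\kappa)$. For a suitable $K=K(n)$ and small $\kappa$, Lemma \ref{lem:dens} forces $u\le t+K+1$ in $B_{1/16}$. Likewise $u\ge t-K-1$ there. Since $|p|\le\sigma\cdot\nabla u$, \eqref{eq:flux} concludes the proof.
\end{proof}

\begin{lemma}\label{lem:exit}
There is $c_1>0$ such that a solution in $B_r$ with $m(r)<c_1Q(\theta r)$ is harmonic in $B_{\theta r}$, with $\sigma=\nabla u$ there.
\end{lemma}

\begin{proof}
Fix $y\in B_{\theta r}$ and write $Q_y,m_y,\ell_y$ for the quantities centered at $y$. Let $r_j=\theta^jr/2$ and $q_0=Q_y(r/4)$. Then $q_0>0$ and $m_y(r_0)\le\delta q_0$ with $\delta=Cc_1$. Suppose that $m_y(r_i)\le2^{-i}\delta q_0$ for all $i\le j$. By \eqref{eq:basic} and \eqref{eq:M2},
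$$Q_y(s)\ge q_0-C\delta q_0\ge q_0/2\quad\text{for }r_{j+1}/2\le s\le r/4.$$
Lemma \ref{lem:thin} applies at the scale $r_j$ with $\kappa=C\delta$, and gives $m_y(r_{j+1})\le m_y(r_j)/2$ if $c_1$ is small. By induction, $Q_y(s)\ge q_0/2$ for all $s\le r/4$. Hence $q>0$, and $p=0$, a.e.\ in $B_{\theta r}$.
\end{proof}

\subsection{The direction of the stress}

The next result gains a power over the trivial bound $\T\le2\E$. Its last part is an integral version of the fact that disjoint minimal graphs are almost parallel, which underlies the regularity of minimal foliations \cite{So}.

\begin{proposition}\label{prop:tilt}
Let $\gamma:=\frac1{8(n+1)}$ and let $u$ be a solution in $B_1$. If $\e\le c$ and $\E(r)\le\e$ for all $r\in[\e^2,1]$, then $\T(\e^2)\le\e^{1+\gamma}$.
\end{proposition}

\begin{proof}
Put $\eta^2:=\e^{1+2\gamma}$. By \eqref{eq:W1p}, scaling and H\"older's inequality,
\begin{equation}\label{eq:small}
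\int_E|\nabla q|\le C\e\,r^{n-1}\big(|E|/r^n\big)^{8\gamma}\quad\text{for }E\subset B_r,\ r\in[\e^2,1/2].
\end{equation}

\step{Step 1: Almost calibrated sets.} Since $|\{q>1/8\}\cap B_r|\le C\e r^n$, the coarea formula and \eqref{eq:small} give
$$\int_{1/8}^{1/4}P(\{q<s\};B_r)\,ds\le C\e^{1+8\gamma}r^{n-1}.$$
There are $O(|\log\e|)$ dyadic radii in $[\e^2,1/2]$. So we can choose $s\in(1/8,1/4)$ such that $G:=\{q<s\}$ satisfies $P(G;B_r)\le\eta^2r^{n-1}$ for all $r$ in that range.

Let $Z:=\sigma/\max\{|\sigma|,1/2\}$. Then $|Z|\le1$, $|Z-\sigma|\le2q$, $|\Div Z|\le C|\nabla q|$, and $Z=\nabla u/|\nabla u|$ on $G$. To a set $F$ we associate the nonnegative measure
$$\mathsf d_F:=|D\chi_F|-[Z\cdot D\chi_F].$$
If $v=T((u-t)/\delta)$, the product rule gives $|D(v\chi_G)|-[Z\cdot D(v\chi_G)]\le2|D\chi_G|$. Letting $\delta\to0$, we see that, for every $t$, the set $F_t:=G\cap\{u>t\}$ has finite perimeter in $B_{1/2}$ and
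\begin{equation}\label{eq:defect}
\mathsf d_{F_t}(B_r)\le2\eta^2r^{n-1}\quad\text{for }r\in[\e^2,1/2].
\end{equation}

\step{Step 2: Decay of the excess.} Let $F=F_t$ and $r\in[\e^2,1/4]$. Let $e$ be optimal for $\E(2r)$, and let $\zeta$ be a cut-off function between $B_r$ and $B_{2r}$. Then
$$\int\zeta\,d\big(|D\chi_F|-e\cdot D\chi_F\big)=\int\zeta\,d\mathsf d_F-\int_F\big((Z-e)\cdot\nabla\zeta+\zeta\Div Z\big)\le C\sqrt\e\,r^{n-1},$$
so that $\Exc(F,r)\le C\sqrt\e$. Suppose that $F'\triangle F\subset\subset B_r$ and $P(F';B_r)\le P(F;B_r)$. Lemma \ref{lem:flat} gives $|F\triangle F'|\le C\e^{1/4}r^n$. Hence, by \eqref{eq:small} and \eqref{eq:defect},
\begin{equation}\label{eq:dev}
P(F;B_r)-P(F';B_r)+\mathsf d_{F'}(B_r)=\mathsf d_F(B_r)+\int(\chi_{F'}-\chi_F)\Div Z\le C\eta^2r^{n-1}.
\end{equation}
In particular $\Dev(F,r)\le C\eta^2$. Iterating Theorem \ref{thm:gmt}-(iii) from the radius $1/4$, we obtain $\Exc(F,r)\le C(r\sqrt\e+\eta^2)$. Therefore
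\begin{equation}\label{eq:exc}
\Exc(F_t,r)\le C\eta^2\quad\text{for all }t\text{ and all }r\in[\e^2,2\e].
\end{equation}

\step{Step 3: A common direction.} Let $r_0:=4\e^2$. Since $\nabla u\ne0$ on $G$, the function $t\mapsto|F_t\cap B_{r_0}|$ is continuous. It runs from at least $(1-C\e)|B_{r_0}|$ down to $0$. So, for $|s|\le r_0/2$, one of the sets $F_t$, which we call $F^s$, has the same measure in $B_{r_0}$ as $\{x_n>s\}$.

Fix $s$. For each radius $r=2^ir_0\le\e$, \eqref{eq:exc} and Lemma \ref{lem:flat} provide a half-space $H_r=\{x\cdot e_r>s_r\}$ with $|(F^s\triangle H_r)\cap B_r|\le C\eta r^n$. The choice of $F^s$ implies $|s_{r_0}-s|\le C\eta r_0$. Comparing $H_r$ and $H_{2r}$ in $B_r$, we get by induction
$$|s_r|\le3r/4,\qquad|e_{2r}-e_r|\le C\eta,\qquad|s_{2r}-s_r|\le C\eta r.$$
At the last radius $R\in(\e/2,\e]$ we thus have $|s_R|\le r_0+C\eta R\le C\eta R$, and $|e_R-e_{r_0}|\le C\eta_1$, where $\eta_1:=\eta|\log\e|$.

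The sets $F^s$ are nested. For two values of $s$, one of the two half-spaces $H_R$ is therefore contained in the other, up to a subset of $B_R$ of measure $C\eta R^n$. Both boundaries pass within $C\eta R$ of the origin, so the two normals differ by at most $C\eta$. After a rotation, we conclude that
\begin{equation}\label{eq:common}
|(F^s\triangle\{x_n>s\})\cap B_{r_0}|\le C\eta_1r_0^n\quad\text{for all }|s|\le r_0/2.
\end{equation}

\step{Step 4: Conclusion.} Rescale so that $r_0=1$, and let $H=\{x_n>s\}$. Let $F'$ minimize $P(\,\cdot\,;B_2)$ among the sets which agree with $F^s$ outside $B_1$. By \eqref{eq:dev}, $\mathsf d_{F'}(B_2)\le C\eta^2$. By \eqref{eq:exc}, Lemma \ref{lem:flat}-(ii) and \eqref{eq:common}, $|(F'\triangle H)\cap B_1|\le C\eta_1$. Theorem \ref{thm:gmt}-(ii) shows that $(F'\triangle H)\cap B_{1/2}\subset\{|x_n-s|\le C\eta_1\}$.

Let $\zeta$ be a cut-off function between $B_{1/4}$ and $B_{1/2}$. We have $[(Z-e_n)\cdot D\chi_{F'}]\ge-\mathsf d_{F'}$. So the divergence theorem between $\partial F'$ and $\partial H$ gives, for a.e.\ $s$,
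$$\int_{\{x_n=s\}}\zeta^2(1-Z_n)\,d\HH^{n-1}\le C\eta^2+C\int_{B_{1/2}\cap\{|x_n-s|\le C\eta_1\}}\big(\zeta|Z-e_n|+|\nabla q|\big)\,dx.$$
Integrate in $s$ and use $1-Z_n\ge\frac12|Z-e_n|^2$. Then
$$\int\zeta^2|Z-e_n|^2\le C\eta^2+C\eta_1\int\zeta|Z-e_n|+C\eta_1\e,$$
so the left side is at most $C\eta_1^2$. Finally, $\int_{B_{1/4}}|Z-\sigma|^2\le C\int_{B_{1/4}}q^{1+1/n}\le C\e^{1+1/n}$ by \eqref{eq:W1p}. Thus, in the original variables, $\T(\e^2)\le C\eta_1^2\le\e^{1+\gamma}$.
\end{proof}

\subsection{The iteration}

\begin{theorem}\label{thm:eps}
There is $\alpha=\alpha(n)>0$ such that the following holds for solutions in $B_1$.
\begin{itemize}
\item[(i)] For every $\e>0$ there is $\e_*(\e)>0$ such that $\fint_{B_1}(1-\sigma\cdot e)\le\e_*(\e)$ implies $\|\sigma-e\|_{C^{0,\alpha}(B_{1/2})}\le\e$.
\item[(ii)] There is $\bar\e=\bar\e(n)>0$ such that $\Os(1)\le\bar\e$ implies $[\sigma]_{C^{0,\alpha}(B_{\theta^3})}\le C$.
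\end{itemize}
\end{theorem}

\begin{proof}
We claim that, for all small $\e_0$, if $\E(1)$ is small enough in terms of $\e_0$, then
\begin{equation}\label{eq:camp}
\Os(r)\le C\e_0r^{2\alpha}\quad\text{for all }r\le1.
\end{equation}
Applied around each point of $B_{3/4}$, this gives (i) by Campanato's theorem.

\step{Step 1: The induction.} Put $r_j=\theta^j$, $\e_j=\e_0r_j^{2\alpha}$, $Q_j=Q(r_j)$ and $m_j=\min\{m(r_j),1\}$. Let $J\le\infty$ be the first index with $m(r_J)<c_1Q_{J+1}$. We prove that, for all $j\le J$,
\begin{equation}\label{eq:ind}
Q_j\le\e_j,\qquad Q_jm_j^\beta\le c_2\e_j^{1+\beta},\qquad\T(r_j)\le\e_j^{1+\gamma/2}.
\end{equation}
The constants $\beta$, $\alpha$ and $c_2$ are chosen below, in this order, and depend on $n$ only. If $\E(1)$ is small enough, \eqref{eq:ind} holds as long as $r_j\ge\theta^2\e_0^4$. So let $j<J$ with $r_j\le\e_0^4$, and assume \eqref{eq:ind} up to $j$.

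Since $j<J$ and $q\le1/2$, we have $Q_{j+1}\le Cm_j$. Also $Q_{j+1}\le CQ_j$. Hence
$$Q_{j+1}^{1+\beta}\le CQ_jm_j^\beta\le Cc_2\e_j^{1+\beta}\le\e_{j+1}^{1+\beta}$$
for small $c_2$. This is the first inequality.

By \eqref{eq:basic} at the scale $r_{j-1}$ and by \eqref{eq:M1},
$$Q_{j+1}\le Q_j-c\,\ell(r_j/2)+N_j,\qquad N_j:=C\e_j^{1+\gamma/2}.$$
Let $\delta\in(0,1/2)$ and distinguish two cases.
\begin{itemize}
\item If $Q_{j+1}\le(1-\delta)Q_j+N_j$, we simply use $m_{j+1}\le\theta^{-n}m_j$.
\item Otherwise, $c\,\ell(r_j/2)<\delta Q_j$ and $Q_j<2Q_{j+1}\le CQ(r_j/8)$. Lemma \ref{lem:thin} then gives $m_{j+1}\le C\delta m_j\le m_j/2$, once $\delta=\delta(n)$ is fixed small enough.
\end{itemize}
Choose $\beta\in(0,\gamma/2)$ with $(1-\delta)\theta^{-n\beta}\le2^{-\beta}$. In both cases,
$$Q_{j+1}m_{j+1}^\beta\le2^{-\beta}c_2\e_j^{1+\beta}+N_j.$$
Choose $\alpha<\gamma/32$ with $\theta^{2\alpha(1+\beta)}>2^{-\beta}$. For small $\e_0$, the second inequality follows.

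For the third, set $\e:=\e_{j+1}^{1-\gamma/8}$ and $R:=r_{j+1}/\e^2$. Then $R\le r_{j+1}^{1-4\alpha}\e_0^{-2}\le1$. For $r\in[r_{j+1},R]$, the induction hypothesis gives
$$\E(r)\le C\e_0r^{2\alpha}\le C\e_{j+1}^{1-4\alpha}\le\e.$$
Proposition \ref{prop:tilt} in $B_R$ yields $\T(r_{j+1})\le\e^{1+\gamma}\le\e_{j+1}^{1+\gamma/2}$, and the induction is complete.

Since $\Os\le\T$, \eqref{eq:camp} holds for $r\ge r_{J+1}$, and for all $r$ if $J=\infty$. If $J<\infty$, then $\sigma$ is harmonic in $B_{r_{J+1}}$ by Lemma \ref{lem:exit}. So $\Os(r)\le C(r/r_J)^2\e_J$ for $r\le r_{J+1}$, and \eqref{eq:camp} is proved.

\step{Step 2: Proof of (ii).} Let $\xi=\fint_{B_1}\sigma$, so that $\E(1)=1-|\xi|$, and let $\e_*=\e_*(1)$. If $1-|\xi|\le\e_*$, we apply (i). Otherwise $q_\xi:=\frac12(1-|\xi|^2)\ge\e_*/2$, while $\fint_{B_1}|q-q_\xi|\le\sqrt{\bar\e}$. For small $\bar\e$ we get $Q(r)\ge\e_*/4$ for $r\ge\theta^2$. From $\Lambda=\Delta(q-q_\xi)+A$ and \eqref{eq:null} we get $\ell(1/2)\le C\sqrt{\bar\e}$. Lemma \ref{lem:thin} gives $m(\theta)\le C\sqrt{\bar\e}/\e_*<c_1Q(\theta^2)$. By Lemma \ref{lem:exit}, the bounded field $\sigma$ is harmonic in $B_{\theta^2}$.
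\end{proof}

\section{Rigidity of entire limits}\label{sec:lim}

In this section $3\le n\le7$. We allow blow-ups of $u$ to take infinite values.

\begin{definition}
A pair $(u,\sigma)$, with $u:\R^n\to[-\infty,+\infty]$, is a \emph{limit pair} if there are solutions $u_k$ in $B_{R_k}$, with $R_k\to\infty$, such that $u_k\to u$ a.e.\ and $\sigma_k\to\sigma$ locally weakly* in $L^\infty$. We then call $\sigma$ a \emph{limit stress}. We write $u_*(z):=\lim_{r\to0}\operatorname{ess\,inf}_{B_r(z)}u$, and set $w:=u-x_n$, $w_*:=u_*-x_n$.
\end{definition}

By \eqref{eq:flux}, the truncations of solutions are locally bounded in $BV$. So every sequence of solutions in $B_{R_k}$ has a subsequence converging to a limit pair. A diagonal argument shows that the class of limit pairs is sequentially compact for the same convergence. It has the same invariances as the class of solutions.

\subsection{First properties}

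\begin{lemma}\label{lem:lim}
Let $(u,\sigma)$ be a limit pair.
\begin{itemize}
\item[(i)] $u=u_*$ a.e. If limit pairs $(u^j,\sigma^j)$ converge to $(u,\sigma)$, $z_j\to z$ and $u^j_*(z_j)\to t$, then $u_*(z)\le t$. If $t=-\infty$, the set $\{u=-\infty\}$ has positive measure in every neighborhood of $z$.
\item[(ii)] If $g(u)=x_n$ a.e.\ in an open set, with $g$ bounded and $0\le g'\le1$, then $\sigma=e_n$ in that set.
\item[(iii)] Let $\Phi$ be smooth in a ball $B$, with $\Div DW(\nabla\Phi)>0$ a.e. If $u\ge\Phi$ a.e.\ outside a compact subset of $B$, then $u\ge\Phi$ a.e.\ in $B$.
\end{itemize}
\end{lemma}

\begin{proof}
If $t>u_*(z)$ and $r>0$, then for large $k$ we have $u_k<t$ somewhere in $B_r(z)$. Lemma \ref{lem:dens} gives $|\{u\le t+r\}\cap B_{2r}(z)|\ge cr^n$ in the limit. This bound implies (i). For (ii), test $\Div(\sigma_k-e_n)=0$ with $\zeta(g(u_k)-x_n)$ and use \eqref{eq:coerc}; this shows that $\sigma_k\to e_n$ in $L^2_\loc$. For (iii), the monotonicity of $DW$ gives, for $0\le\zeta\in C_c^\infty(B)$,
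$$\int\zeta\,T(\Phi-u_k)\Div DW(\nabla\Phi)\le2\int T(\Phi-u_k)|\nabla\zeta|.$$
Take $\zeta=1$ near the compact set and let $k\to\infty$.
\end{proof}

We say that $\sigma$ \emph{calibrates} a set $F$ if $[\sigma\cdot D\chi_F]=|D\chi_F|$. For $F=\{x_n>s\}$, this means that the normal trace of $\sigma$ on $\{x_n=s\}$ is $1$. That property is preserved under weak* limits of $\sigma$ and limits of $s$.

\begin{lemma}\label{lem:cal}
Let $(u,\sigma)$ be a limit pair.
\begin{itemize}
\item[(i)] A calibrated set is $\emptyset$, $\R^n$ or a half-space. All calibrated half-spaces have the same inner normal.
\item[(ii)] If $v_k\in W^{1,1}_\loc$, $v_k\to v$ and $|\nabla v_k|-\sigma_k\cdot\nabla v_k\to0$ in $L^1_\loc$, then $|\nabla v_k|\rightharpoonup|Dv|$, and $\{v>t\}$ is calibrated for a.e.\ $t$.
\item[(iii)] The sets $\{u=+\infty\}$ and $\{u>-\infty\}$ are calibrated.
\end{itemize}
\end{lemma}

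\begin{proof}
A calibrated set minimizes perimeter, so Theorem \ref{thm:gmt}-(i) applies. By the submodularity of the perimeter, unions and intersections of two calibrated sets are calibrated. Two calibrated half-spaces are therefore nested or complementary, and the second option contradicts the linearity of the pairing. In (ii), $|\nabla v_k|$ converges in distributions to $\Div(v\sigma)$. Hence $|Dv|\le[\sigma\cdot Dv]\le|Dv|$, and we use the coarea formula. For (iii), apply (ii) to $T(u_k/K_k)$ and to $T(1+u_k/K_k)$, where $K_k\to\infty$ slowly.
\end{proof}

Given $\e>0$, we call a ball $B_L(x',0)$ \emph{$\e$-good} if $\fint_{B_{2L}(x',0)}(1-\sigma_n)<\e_*(\e)$. By Theorem \ref{thm:eps}, $|\sigma_k-e_n|\le\e$ in such a ball for large $k$. Since $\nabla u_k=\mu_k\sigma_k$ with $\mu_k\ge1$, it follows that
\begin{equation}\label{eq:cone}
w(z)\ge w(y)-\e|z-y|\quad\text{whenever }z_n-y_n\ge\e|z-y|,
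\end{equation}
for all points $y,z$ of the ball at which $u_k\to u$.

\begin{lemma}\label{lem:good}
Assume that $\sigma$ calibrates $\{x_n>0\}$ and let $L\le R$. In any ball of $\R^{n-1}$ of radius $R$, the points $x'$ for which $B_L(x',0)$ is not $\e$-good form a fraction at most $C(\e)L^2/R^2$.
\end{lemma}

\begin{proof}
The function $N(s):=\int\zeta^2(x')(1-\sigma_n)(x',s)\,dx'$ is Lipschitz and $N(0)=0$. Since $\Div\sigma=0$ and $|\sigma-\sigma_ne_n|^2\le2(1-\sigma_n)$, we have $|N'|\le2\|\nabla\zeta\|_{L^2}\sqrt{2N}$. So $N(s)\le2s^2\|\nabla\zeta\|_{L^2}^2$. Thus $\int_{B'_{3R}\times(-2L,2L)}(1-\sigma_n)\le CL^3R^{n-3}$, and Chebyshev's inequality concludes.
\end{proof}

\begin{lemma}\label{lem:smp}
Assume that $u\ge\kappa x_n$ in $\{x_n>0\}$ and that $u_*(z)=\kappa z_n$ at a point with $z_n>0$. Then $u_*=\kappa x_n$ on $\{x_n=z_n\}$. If $\kappa=1$, then $u_*=x_n$ on $\{0<x_n\le z_n\}$.
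\end{lemma}

\begin{proof}
The set $S:=\{x_n>0,\ u_*=\kappa x_n\}$ is relatively closed in $\{x_n>0\}$. Let $\overline B_R(y)\subset\{x_n>0\}$ meet $S$ at the single point $\bar z\in\partial B_R(y)$. We claim that $\bar z-y$ is vertical, and that it points downwards if $\kappa=1$.

Suppose not, and consider Hopf's barrier
$$\Phi=\kappa x_n+\delta\psi,\qquad\psi=\exp(-K|x-y|^2)-\exp(-KR^2),$$
in a small ball $B$ centered at $\bar z$. Almost everywhere, $\Div DW(\nabla\Phi)$ is a positive multiple of $\Delta\psi$ where $|\nabla\Phi|<1$. Elsewhere it is a positive multiple of $\Delta\psi-D^2\psi\,\nu\cdot\nu$, where $\nu=\nabla\Phi/|\nabla\Phi|$ tends to $\pm e_n$ as $\delta\to0$. If $\bar z-y$ is not vertical, both expressions are positive in $B$, for $K$ large and then $\delta$ small. If $\kappa=1$ and $\bar z-y$ points upwards, then $\partial_n\psi<0$ in $\overline B$. So $|\nabla\Phi|<1$ for small $\delta$, and only the first expression occurs.

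For small $\delta$ we have $u_*>\Phi$ on $\partial B$. Lemma \ref{lem:lim}-(iii), applied to $\Phi$ plus a small constant, gives $u_*(\bar z)>\Phi(\bar z)=\kappa\bar z_n$, a contradiction.

By the Bony--Brezis theorem \cite{Bo,Br}, a closed set is invariant under the flow of a Lipschitz field whose scalar product with all its exterior normals is nonpositive. Here this applies to constant horizontal fields, and also to $-e_n$ if $\kappa=1$.
\end{proof}

\subsection{Envelopes of the level sets}

Throughout this subsection, $(u,\sigma)$ is a limit pair, $\sigma$ calibrates $\{x_n>0\}$, and $u$ is finite a.e.\ in $D:=\{0<x_n<s_1\}$, where $s_1\le\infty$. If $s_1<\infty$, we assume that $\sigma$ also calibrates $\{x_n>s_1\}$. We shall sometimes require that
\begin{equation}\label{eq:H}
\begin{cases}\text{either }s_1<\infty,\\
\text{or }w\ge0\text{ in }D\text{, and }w_*\to\infty\text{ at infinity in each cone }\{x_n\ge\vartheta|x|\},\ \vartheta>0.\end{cases}
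\end{equation}

Fix $t\in\R$. A continuous function $\phi$ on $\R^{n-1}$ is a \emph{lower barrier} if $\phi\le s_1$ and
$$w\le t-\phi(x')\quad\text{a.e.\ in }D\cap\{x_n<\phi(x')\}.$$
It is an \emph{upper barrier} if $\phi\ge0$ and
$$w\ge t-\phi(x')\quad\text{a.e.\ in }D\cap\{x_n>\phi(x')\}.$$
Zero is a lower barrier. Under \eqref{eq:H}, the constant $s_1$ or $t_+$ is an upper barrier. Let $f^-$ be the supremum of the lower barriers and $f^+$ the infimum of the upper ones. These functions are respectively lower and upper semicontinuous. Being monotone limits of barriers, they satisfy the same a.e.\ inequalities. In particular $f^-\not\equiv\infty$. We finally set
$$h^-(x'):=\inf_{z'}\big(f^-(z')+|x'-z'|\big),\qquad h^+(x'):=\sup_{z'}\big(f^+(z')-|x'-z'|\big).$$

\begin{lemma}\label{lem:env}
The function $h^-\ge0$ is $1$-Lipschitz and $\M h^-\le0$ in the viscosity sense. Under \eqref{eq:H}, $h^+$ is bounded and $1$-Lipschitz, and $\M h^+\ge0$.
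\end{lemma}

\begin{proof}
The extrema defining $h^\pm$ are attained, and $\M$ commutes with translations and with the addition of constants. So it suffices to prove the inequalities for $f^\pm$.

Suppose that a smooth $\phi$ touches $f^-$ strictly from below at $x'_0$, with $\M\phi(x_0')>0$. Then $\phi(x_0')<s_1$, for otherwise $\phi$ would have a local maximum at $x_0'$. Choose $r,\delta>0$ so that $\tilde\phi:=\phi+\delta$ satisfies $0<\tilde\phi<s_1$ and $\M\tilde\phi>0$ in $B'_r(x_0')$, and $\tilde\phi\le f^-$ in $B'_r(x_0')\setminus B'_{r/2}(x_0')$. Put
$$\Phi:=t+x_n-\tilde\phi,\qquad\Phi_j:=\Phi+j(x_n-\tilde\phi)_+.$$
Since $|\nabla\Phi_j|\ge1$, the field $N:=DW(\nabla\Phi_j)=(-\nabla\phi,1)/\sqrt{1+|\nabla\phi|^2}$ does not depend on $j$, and $\Div N=-\M\phi$.

Let $\zeta(x')$ be a cut-off function between the two balls. Test $\Div(\sigma_k-N)=\M\phi$ in $\{x_n>0\}$ with $\zeta T(u_k-\Phi_j)$, which for large $j$ vanishes slightly above the graph of $\tilde\phi$. Use the monotonicity of $DW$ and $N_n\le1$, and let $j\to\infty$. With $U:=\{0<x_n<\tilde\phi\}$, we get
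$$\int_U\zeta\,T(u_k-\Phi)\M\phi\le2\int_UT(u_k-\Phi)|\nabla\zeta|+\int_{\{x_n=0\}}\zeta(1-\sigma_k\cdot e_n)\,d\HH^{n-1}.$$
As $k\to\infty$, the first term on the right tends to $0$ because $\tilde\phi\le f^-$ where $\nabla\zeta\ne0$. The second tends to $0$ because $\{x_n>0\}$ is calibrated. So $u\le\Phi$ in $U\cap\{\zeta>0\}$. Then $\zeta\tilde\phi$ is a lower barrier which exceeds $f^-$ at $x_0'$, a contradiction.

If $s_1<\infty$, the statement for $f^+$ follows by applying this to $-u(x',s_1-x_n)$. If $s_1=\infty$, we repeat the argument with reversed inequalities. Now $\tilde\phi=\phi-\delta>0$ and $\Phi_j=\Phi-j(\tilde\phi-x_n)_+$. The test function is $\zeta(x')\chi(x_n)T(\Phi_j-u_k)$, where $\chi$ cuts off at heights above which $w\ge t$ over $B'_r(x'_0)$. Such heights exist by \eqref{eq:H}. The term containing $\chi'$ disappears in the limit, and there is no boundary term.
\end{proof}

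\begin{proposition}\label{prop:rigid}
Under \eqref{eq:H}, $\sigma=e_n$ in $D$.
\end{proposition}

\begin{proof}
Let $b^-:=\inf f^-=\inf h^-$ and $b^+:=\sup f^+=\sup h^+$. We show that $b^+\le b^-$. Suppose that $d:=b^+-b^->0$, and let $\e=d/16$.

\step{Step 1: Almost every column contains a drop of $w$.} By Lemmas \ref{lem:env} and \ref{lem:harnack}, all but a fraction $o(1)$ of the points $x'\in B'_R$ satisfy $h^-(x')\le b^-+\e$ and $h^+(x')\ge b^+-\e$, as $R\to\infty$. For such an $x'$, there are points of $\overline B{}'_\e(x')$ where $f^-\le b^-+\e$, and where $f^+\ge b^+-\e$. So the constants $b^-+2\e$ and $b^+-2\e$ cannot be barriers near these points. This yields sets of positive measure of points $y,z\in D$ such that $|y'-x'|,|z'-x'|\le2\e$ and
\begin{equation}\label{eq:drop}
y_n<b^-+2\e,\quad w(y)>t-b^--2\e,\qquad z_n>b^+-2\e,\quad w(z)<t-b^++2\e.
\end{equation}
In particular $z_n-y_n\ge d/2$ and $w(z)\le w(y)-d/2$.

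\step{Step 2: The slab.} Let $s_1<\infty$, $L=2s_1$ and $\e'=d/(8L)$. By Lemma \ref{lem:good}, for large $R$ we can choose $x'$ as in Step 1 with $B_L(x',0)$ an $\e'$-good ball. Then \eqref{eq:drop} contradicts \eqref{eq:cone}.

\step{Step 3: The half-space.} Let $s_1=\infty$. Then $0<b^+\le t$. Fix a small $\vartheta>0$. Since $w(z)<t$, \eqref{eq:H} gives $z_n\le\vartheta R$ when $R$ is large. Let $\mathcal G$ be the set of $x'\in B'_R$ for which $B_{2\vartheta R}(x',0)$ is $\frac1{16}$-good. By Lemma \ref{lem:good}, it misses a fraction at most $C\vartheta^2$ of $B'_R$.

Let $x'\in\mathcal G$ be as in Step 1. By \eqref{eq:cone}, we can replace $y$ by a point $(x',s)$ with $\e<s-y_n<2\e$, and $z$ by a point $(x',s')$ with $\e<z_n-s'<2\e$. The values of $w$ in \eqref{eq:drop} deteriorate by at most $\e$. So $\min\{w,t\}$ decreases by at least $d/2$ between two points of the segment $\{x'\}\times(0,\vartheta R)$. Let $\bar w_k$ be the truncation of $w_k=u_k-x_n$ at the levels $-1$ and $t$. For a.e.\ such $x'$ we obtain
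\begin{equation}\label{eq:drop2}
\liminf_k\int_0^{\vartheta R}(\partial_n\bar w_k)_-(x',s)\,ds\ge d/2.
\end{equation}

On the other hand, let $\tau_k=\sigma_k-e_n$ and $O_k=\{x_n>0,\ -1<w_k<t\}$. Let $\zeta$ be a cut-off function between $B_{2R}$ and $B_{4R}$. Test $\Div\tau_k=0$ in $\{x_n>0\}$ with $\zeta^2(t-\bar w_k)$. The boundary term has a favorable sign because $\tau_k\cdot e_n\le0$. The set $\{x_n>0,\ w_k\le-1\}$ has vanishing measure in $B_{4R}$ because $w\ge0$. Using \eqref{eq:coerc}, we get
$$\frac12\int_{O_k}\zeta^2|\tau_k|^2\le2(t+1)\int_{O_k}\zeta|\tau_k||\nabla\zeta|+o(1).$$
So $\limsup_k\int_{O_k\cap B_{2R}}|\tau_k|^2\le C(t+1)^2R^{n-2}$. In a good ball, $\sigma_k\cdot e_n>0$ for large $k$, hence $(\partial_n\bar w_k)_-\le|\tau_k|\chi_{O_k}$. By the Cauchy--Schwarz inequality and Fatou's lemma, \eqref{eq:drop2} holds on a subset of $\mathcal G$ of measure at most $C\vartheta(t+1)^2d^{-2}R^{n-1}$. Choosing $\vartheta$ small and then $R$ large gives a contradiction.

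\step{Step 4: Conclusion.} Write $b(t)$ for $b^-$. Since $f^+\le b(t)\le f^-$, we have, a.e.\ in $D$,
$$u\le t+x_n-b(t)\quad\text{if }x_n<b(t),\qquad u\ge t+x_n-b(t)\quad\text{if }x_n>b(t).$$
Thus $\{u>t\}\cap D=\{x_n>b(t)\}\cap D$, and $0\le b(t')-b(t)\le t'-t$ for $t'>t$. It follows that $b(u)=x_n$ a.e.\ in $D$. We conclude by Lemma \ref{lem:lim}-(ii), applied to truncations of $b$.
\end{proof}

\subsection{The half-space theorem}

\begin{theorem}\label{thm:half}
Let $\K$ be a nonempty, sequentially weakly* closed set of limit stresses, invariant under $\sigma\mapsto\sigma(r\,\cdot)$ for all $r>0$. If every element of $\K$ calibrates $\{x_n>0\}$, then some element of $\K$ equals $e_n$ in $\{x_n>0\}$.
\end{theorem}

\begin{proof}
By blowing up at the origin, it is enough to find an element which equals $e_n$ in a slab $\{0<x_n<s\}$.

\step{Step 1: A second calibrated half-space.} Suppose that some $\sigma\in\K$ calibrates $\{x_n>s\}$ with $s>0$. The set of $s'\in[0,s]$ for which $\{x_n>s'\}$ is calibrated is closed. If it is all of $[0,s]$, we are done. Otherwise, let $(s_0,s_1)$ be a component of its complement, and $D=\{s_0<x_n<s_1\}$. Subtract from $u_k$ its median in a ball contained in $D$, and pass to a subsequence. By Lemma \ref{lem:cal}, the limit $u$ is finite a.e.\ in $D$. Proposition \ref{prop:rigid} gives $\sigma=e_n$ in $D$, against the choice of $(s_0,s_1)$.

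We may therefore assume that no element of $\K$ calibrates such a half-space, and we seek a contradiction. Let $D=\{x_n>0\}$. By Lemma \ref{lem:cal}, if $(u,\sigma)$ is a limit pair with $\sigma\in\K$, then $u$ is finite a.e.\ in $D$, or $u\equiv+\infty$ in $D$, or $u\equiv-\infty$ in $D$. Normalizing the medians as above, we fix a pair of the first kind.

\step{Step 2: A lower bound in good balls.} Let $M(r)$ be a median of $u$ in $B_{r/2}(re_n)$. We claim that $|M(r/2)-M(r)|/r$ is bounded. If not, a limit of $(u(r\,\cdot)-M(r))/r$ would have median $0$ in $B_{1/2}(e_n)$ and be infinite on half of $B_{1/4}(e_n/2)$, against the trichotomy above. So $M(2^{-j})$ converges, and we may assume that the limit is $0$.

Let $t<0$. If $f^-(0)>0$, then $u\le t$ in $D$ near the origin, which is false. Hence $h^-(0)=0$. By Lemmas \ref{lem:env} and \ref{lem:harnack}, $h^-\equiv0$, and so $f^-\equiv0$. This means that, for every $t<0$, the set $\{w>2t\}\cap D$ has positive measure near every point of $\partial D$. By \eqref{eq:cone},
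\begin{equation}\label{eq:lowgood}
u\ge(1-\e)x_n\quad\text{in the upper half of every $\e$-good ball.}
\end{equation}

\step{Step 3: $w\ge0$ in $D$.} Suppose that $\kappa:=\inf_Du_*/x_n\in[-\infty,1)$, and pick $\e$ with $1-\e>\max\{\kappa,0\}$. Take a minimizing sequence, and send its points to $e_n$ by horizontal translations and dilations. By Lemma \ref{lem:good}, each rescaled pair has an $\e$-good ball of radius $2$ at a bounded distance from the origin. In the limit we get a pair $(\tilde u,\tilde\sigma)$, for which $\{x_n>0\}$ is calibrated, such that $\tilde u_*(e_n)\le\kappa$, and $\tilde u\ge(1-\e)x_n$ in some half ball $B_2(x',0)\cap D$.

If $\kappa=-\infty$, Lemmas \ref{lem:lim}-(i) and \ref{lem:cal} show that $\tilde u=-\infty$ in a slab $\{0<x_n<s\}$. If $\kappa$ is finite, then $\tilde u\ge\kappa x_n$ in $D$, and Lemma \ref{lem:smp} gives $\tilde u_*(x',1)=\kappa$. Both conclusions contradict the bound in the half ball.

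\step{Step 4: Growth in cones.} Suppose that $w_*(z_j)$ is bounded along a sequence $z_j\to\infty$ in a cone $\{x_n\ge\vartheta|x|\}$. Rescaling by $|z_j|$, we obtain a limit pair with $\tilde\sigma\in\K$, $\tilde u\ge x_n$ in $D$, and $\tilde u_*(z)=z_n$ at some $z\in D$. By Lemmas \ref{lem:smp} and \ref{lem:lim}, $\tilde\sigma=e_n$ in a slab $\{0<x_n<z_n\}$, which was excluded in Step 1.

So \eqref{eq:H} holds. By Proposition \ref{prop:rigid}, $\sigma=e_n$ in $D$, and this was excluded as well.
\end{proof}

\section{Proof of the main results}\label{sec:proof}

\begin{proposition}\label{prop:scale}
Let $3\le n\le7$. There is $\bar r=\bar r(n)>0$ such that every solution in $B_1$ satisfies $\Os(r)\le\bar\e$ for some $r\in[\bar r,1]$.
\end{proposition}

\begin{proof}
If not, there are solutions $u_k$ in $B_k$ with $\Os(r)>\bar\e$ for all $r\in[1/k,k]$. Let $\K_0$ be the set of limit stresses of all sequences of solutions in $B_{R_k}$ with $\Os>\bar\e$ on $[1/R_k,R_k]$, where $R_k\to\infty$. This set is sequentially weakly* closed, and invariant under rotations and dilations. It contains no constant unit vector, since weak convergence to such a vector is strong.

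\step{Step 1: A plastic point.} We drop the index $k$, which is large. Suppose that $|p|\le\delta$ a.e.\ in $B_1$, and let $h$ be the harmonic function equal to $u$ on $\partial B_1$. Since $\Delta u=\Div p$, we have $\|\sigma-\nabla h\|_{L^2(B_1)}\le C\delta$. So $\Os(r)\le Cr^2+C\delta^2r^{-n}$, which is less than $\bar\e$ for suitable $r$ and $\delta$ depending on $n$. Hence there is a Lebesgue point $y\in B_1$ of $\nabla u$, at which $u$ is differentiable and $\varrho(y)\ge c$.

\step{Step 2: An almost closed current.} Let $\chi\ge0$ be smooth, supported in $[-1/2,1/2]$, with integral $1$. In Lemma \ref{lem:renorm} take $g(s)=\tau^{-1}\chi((s-u(y))/\tau)$, and let $\Theta$ be centered at $y$. As $\tau\to0$,
$$\Theta(\tau)\to\varrho(y)^2\int_{B_1}|\nabla u(y)|\,\chi(\nabla u(y)\cdot x)\,dx\ge c.$$
We fix $\tau<1$ with $\Theta(\tau)\ge c$. Since $\mathsf w\le g(u)\sigma\cdot\nabla u$, \eqref{eq:flux} and Proposition \ref{prop:mono} give $c\le\Theta(r)\le C$ for $1\le r\le k/2$.

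There is thus a dyadic $R\in[k^{1/4},k^{1/2}]$ with $\Theta(4R)-\Theta(2R)\le C/\log k$. By \eqref{eq:id2}, Lemma \ref{lem:sign} and \eqref{eq:mono},
$$\int_{B_R(y)}|\curl(\mathsf w\sigma)|\le C\Big(\int_{B_R(y)}\mathsf w\Big)^{1/2}\Big(\int_{B_R(y)}g(u)\frac{|Y|^2}\mu\Big)^{1/2}\le\frac{CR^{n-2}}{\sqrt{\log k}}.$$
Let $L_k=\log\log k$ and $\lambda_k=R/(2L_k)$. Put $\tilde\sigma_k(x)=\sigma(\lambda_kx)$ and $X_k(x)=\lambda_k(\mathsf w\sigma)(\lambda_kx)$. The fields $X_k$ are bounded in $L^1_\loc$, and
$$\tilde\sigma_k\cdot X_k=|X_k|,\qquad\int_{B_2}|X_k|\ge c,\qquad L_k\int_{B_{L_k}}|\curl X_k|\to0.$$

\step{Step 3: A calibrated half-space.} The homotopy operator of the Poincar\'e lemma on $B_L$ has norm at most $CL$ in $L^1$ \cite[Section 4]{IL}. So there are $v_k\in W^{1,1}(B_{L_k})$ with $\|X_k-\nabla v_k\|_{L^1(B_{L_k})}\to0$. Up to constants and a subsequence, $v_k\to v$ in $L^1_\loc$ and $\tilde\sigma_k\to\sigma\in\K_0$. By Lemma \ref{lem:cal}, $v$ is not constant and $\sigma$ calibrates a half-space. After a rotation and a blow-down, we find an element of $\K_0$ which calibrates $\{x_n>0\}$.

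\step{Step 4: Conclusion.} Apply Theorem \ref{thm:half} to the set of elements of $\K_0$ which calibrate $\{x_n>0\}$. It shows that
$$\K_1:=\{\sigma\in\K_0:\ \sigma=e_n\text{ in }\{x_n>0\}\}$$
is not empty. Apply it again to $\{\sigma(-\,\cdot):\sigma\in\K_1\}$, which corresponds to the symmetry $u\mapsto-u(-\,\cdot)$. We obtain $e_n\in\K_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $u$ be a solution in $B_1$. Apply Proposition \ref{prop:scale} and Theorem \ref{thm:eps}-(ii) in $B_{1/4}(x)$, for each $x\in B_{3/4}$. They bound the $C^{0,\alpha}$ seminorm of $\sigma$ in a ball of center $x$ and fixed radius. Since $|\sigma|\le1$, we get $[\sigma]_{C^{0,\alpha}(B_{3/4})}\le C$. By Lemma \ref{lem:approx} and scaling, the estimate passes to all local minimizers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:partial}]
By Lemmas \ref{lem:approx} and \ref{lem:H1}, $\sigma\in H^1_\loc$. So $r^{2-n}\int_{B_r(x)}|\nabla\sigma|^2\to0$ as $r\to0$, for $\HH^{n-2}$-a.e.\ $x$. At such a point, Poincar\'e's inequality gives a ball on which the mean square oscillation of $\sigma$ is less than $\bar\e$. The same holds for the approximating stresses, and Theorem \ref{thm:eps}-(ii) shows that $\sigma$ is $C^{0,\alpha}$ near $x$.
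\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The variations $u+s\zeta$ and $(1+s\zeta)u$ give $\Div\sigma=0$ and $[\sigma\cdot Du]^s=|D^su|$. Since $\sigma$ is continuous, the latter means that $D^su=\sigma|D^su|$ and that $|\sigma|=1$ a.e.\ for $|D^su|$. This is the flow rule. If $\sigma(x)\ne0$ and $r$ is small, then $u$ is nondecreasing in $B_r(x)$ along every direction $e$ with $e\cdot\sigma(x)\ge Kr^\alpha$, where $K$ is a local H\"older constant of $\sigma$. The superlevel sets are therefore epigraphs of $C^{1,\alpha}$ functions near $x$, with normal $\sigma/|\sigma|$. For (ii), let $r\to\infty$ in Theorem \ref{thm:main} and use the flow rule.
\end{proof}

\end{document}
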